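# The Fermi surface of the mean-field electron gas in its true ground state

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider fermions on the three-dimensional torus in the mean-field regime, for a class of interactions that includes the Coulomb potential with any coupling constant. We prove that the momentum distribution of the exact ground state has a jump of height $1-O(k_F^{-2+\varepsilon})$ at the free Fermi surface, and that it obeys the Daniel–Vosko formula of the random phase approximation. Such results were known only for trial states. We also prove that the ground state is unique, and we determine the spectral gap and the energies needed to add or remove a particle.

## 1. Results

Write $\kappa=k_F$, $B=\{p\in\mathbb Z^3:|p|\le\kappa\}$ and $N=|B|$. For $M$ spinless fermions on $(\mathbb R/2\pi\mathbb Z)^3$, let
$$H_M=-\sum_{j=1}^M\Delta_{x_j}+\sum_{i<j}\sum_{k\in\mathbb Z^3}g_ke^{ik\cdot(x_i-x_j)},\qquad g_k=\frac{v_k}{\kappa},\quad v_0=0,$$
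and let $E_M$ be the lowest eigenvalue of $H_M$.

**Assumption.** The sequence $v$ is fixed and $0\le v_k=v_{-k}\le C|k|^{-2}$. Either $v_k$ is a nonincreasing function of $|k|$ for $k\ne0$, or $\sum_kv_k<\infty$.

This includes the Coulomb potential $v_k=\gamma|k|^{-2}$ for every $\gamma>0$. Put
$$m_-=\max_{p\in B}|p|^2,\quad m_+=\min_{p\notin B}|p|^2,\quad \Delta=m_+-m_-,\quad e(p)=\Big||p|^2-\frac{m_++m_-}2\Big|\ge\frac\Delta2 .$$
By the three-square theorem, $\Delta\in\{1,2,3\}$. For $k\neq0$ and $q\in L_k:=\{q\notin B:q-k\in B\}$, define
$$\lambda_{k,q}=|q|^2-|q-k|^2=e(q)+e(q-k),$$
$$\nu_{k,q}=\frac{g_k}\pi\int_0^\infty\frac{(t^2-\lambda_{k,q}^2)(t^2+\lambda_{k,q}^2)^{-2}}{1+2g_k\sum_{q'\in L_k}\lambda_{k,q'}(t^2+\lambda_{k,q'}^2)^{-1}}\,dt .$$
The formula of Daniel and Vosko [DV], in the mean-field form of [BLN], is
$$n^{\rm RPA}(p)=\sum_{k:\,p\in L_k}\nu_{k,p}\quad(p\notin B),\qquad n^{\rm RPA}(p)=\sum_{k:\,p+k\in L_k}\nu_{k,p+k}\quad(p\in B).$$
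Let $a_p$ annihilate a particle of momentum $p$. For a state $\Psi$, set $n(p)=\|a_p\Psi\|^2$ if $p\notin B$, and $n(p)=1-\|a_p\Psi\|^2$ if $p\in B$.

**Theorem 1.** *For large $\kappa$, the ground state of $H_N$ is unique up to a phase. For every $\varepsilon>0$ and all $p\in\mathbb Z^3$, it satisfies*
$$|n(p)-n^{\rm RPA}(p)|\le C_\varepsilon\frac{\kappa^{-2+\varepsilon}}{e(p)},\qquad n(p)\le C_\varepsilon\kappa^{-2+\varepsilon}.$$
*Moreover, $\sum_pn(p)=\sum_pn^{\rm RPA}(p)+O(\kappa^{-1+\varepsilon})\le C$.*

Thus the jump $1-\sup_Bn-\sup_{B^c}n$ is $1-O(\kappa^{-2+\varepsilon})$. The exponent $2$ is optimal unless $v=0$ (see Section 6).

For the second theorem, let $\xi(p)=\sum_{q\in B}g_{p-q}$, and let $\xi_F=\xi(p_0)$ for any $p_0$ with $|p_0|^2=m_-$.

**Theorem 2.** *As $\kappa\to\infty$, the spectral gap of $H_N$ is $\Delta+o(1)$, and*
$$E_{N+1}-E_N=m_+-\xi_F+o(1),\qquad E_N-E_{N-1}=m_--\xi_F+o(1).$$

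### Previous results

The correlation energy was first derived by Benedikter, Nam, Porta, Schlein and Seiringer [BNPSS]. For the Coulomb potential, Christiansen, Hainzl and Nam [CHN2, CHN3] determined $E_N$ up to $O(\kappa^{5/6+\varepsilon})$. A particle can be moved across the Fermi surface at cost $O(1)$, so this precision does not determine $n(p)$ or the quantities in Theorem 2.

The known results on $n(p)$ in this model concern explicit trial states.

* Benedikter and Lill [BL] obtained a jump of at least $1-C\kappa^{-7/4}$ for finitely supported $v$. They singled out the true ground state as a fundamental open problem.
* Benedikter, Lill and Naidu [BLN] proved the formula with error $\kappa^{-7/6+\varepsilon}/e(p)$ for the Coulomb potential, and $\kappa^{-2+\varepsilon}/e(p)$ for summable $v$. They conjectured that it also describes the ground state.
* Ou Yang [O] obtained the error $\kappa^{-3/2+\varepsilon}/e(p)$ for square-summable $v$, after including an exchange term.

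Theorem 1 proves the conjecture of [BLN]. In the Coulomb case, its error is also smaller than those known for trial states. The volume is fixed, as in these works, and we make no claim about the thermodynamic limit.

### Method

To compute the binding energy of a Bose gas, Nam [N] uses $a_0\Psi_N$ as a trial state for $N-1$ particles. The unknown total energies cancel and only a commutator remains. He also bounds moments of the excitation number by commuting it through the eigenvalue equation.

We apply both ideas to all modes near the Fermi surface and remove many excitations at once. The first idea is used in resolvent form, known in field theory as a pull-through formula. No asymptotic formula for $E_N$ is needed.

Three further ideas are borrowed. Bounding cubic operators through anticommutators comes from [Ba, C, CHN3]. Dressed annihilation operators appear in [Br, CHN3]. The matrix equation in Lemma 7 is the ring coupled-cluster equation [SHS].

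**Notation.** $A\prec A'$ means $A\le C_\varepsilon\kappa^\varepsilon A'$ for every $\varepsilon>0$, and $O_\prec$ has the corresponding meaning. Constants may depend on $v$ and on fixed parameters, but not on momenta or vectors. We take $\kappa$ large, and $k$ ranges over $\mathbb Z^3\setminus\{0\}$.

## 2. Preliminaries

### 2.1 Lattice sums

We use three published facts.

**(A)** A plane contains at most $C_\varepsilon R^\varepsilon$ lattice points of the sphere $|x|=R\ge1$ [BR, §2].

**(B)** A nondegenerate integral form $ax^2+bxy+cy^2$ equals $|xp+yk|^2$ for at most $C_\varepsilon f\max(|a|,|b|,|c|)^\varepsilon$ pairs $p,k\in\mathbb Z^3$. Here $f^2$ is the largest square dividing $\gcd(a,b,c)$. This is due to Venkov and Pall; see [ELMV, Prop. 3.4].

**(C)** $\sum_{q\in L_k}\lambda_{k,q}^{-1}\le C\kappa$ uniformly in $k$ ([CHN1, Appendix A]; see [CHN2, Prop. 3.11]).

Let $S=\{p:e(p)\le\kappa\}$, $\alpha_k=|k|^{-2}\min(|k|,\kappa)^{1/2}$ and $\alpha_0=0$. Volume counting gives $|S|\le C\kappa^2$ and $|L_k|\le C\kappa^2\min(|k|,\kappa)$. Hence
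$$g_k^2|L_k|\le C\alpha_k^2,\qquad \sum_k\alpha_k^2\prec1,\qquad \|g\|_2\le C/\kappa .$$

**Lemma 1.** *Uniformly in $p$, $k$, $R\ge1$ and $E\ge\frac12$,*
$$\sum_{|r-p|\le R}\frac1{e(r)}\prec R,\qquad \sum_{|r-p|\le R}\frac1{1+e(r)/\kappa}\prec R\min(R,\kappa),\tag{1}$$
$$\sum_{|q|\le2\kappa}\frac1{e(q)e(q-k)}\prec1,\qquad \|\lambda_{k,\cdot}^{-1}\|_2\prec1,\qquad\sum_kg_k\|\lambda_{k,\cdot}^{-1}\|_2\prec1,\tag{2}$$
$$\sum_k\frac{g_k}{E+e(p-k)}\prec\frac1{\kappa\sqrt E},\qquad\sum_k\frac{g_k}{\kappa+e(p-k)}\prec\kappa^{-2},\tag{3}$$
$$\sum_{p\in S}\frac1{e(p)^2}\Big(\sum_k\frac{\alpha_k}{e(p-k)}\Big)^2\prec1.\tag{4}$$

*Proof.* (1) Slice by coordinate planes and use (A). Each sphere $|r|^2=j\le4\kappa^2$ then has $\prec R$ points in the ball, and summing over $j$ costs a logarithm. For $|r|>2\kappa$, use $e(r)\ge c|r|^2$. This proves the first bound, and the second for $R\ge\kappa$. For $R\le\kappa$, the ball meets $O(R)$ spherical shells of unit width, each in $O(R^2)$ points, and $1+e(r)/\kappa\ge c(1+||r|-\kappa|)$.

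(2) If $|k|\le4\kappa$, fix $|q|^2$ and $|q-k|^2$ and apply (A). If $|k|>4\kappa$, use $e(q-k)\ge c\kappa^2$ and (1). The second bound follows from the first. For the third, note also that $\|\lambda_{k,\cdot}^{-1}\|_2\le C\kappa^{3/2}|k|^{-2}$ when $|k|>4\kappa$.

(3) By (1), the dyadic range $|k|\sim R$ contributes $\prec\kappa^{-1}\min(R/E,1/R)$ to the first sum and $\prec\kappa^{-2}\min(1,\kappa/R)$ to the second.

(4) We first show that, for $R\le\kappa$, $1\le j\le C\kappa^2$ and $j'\le C\kappa^2$,
$$\#\{(p,k):|p|^2=j,\ |p-k|^2=j',\ 0<|k|\le2R\}\prec R^2 .$$
The value $m=|k|^2$ determines the form $|xp+yk|^2$. By (B), the nondegenerate forms contribute $\prec\sum_{f\le2R}f\cdot4R^2/f^2\prec R^2$. In the degenerate case $jm$ is a square, which leaves at most $2R$ values of $m$. Each has $\prec R$ vectors $k$, and each $k$ has at most two parallel vectors $p$. This proves the count.

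Let $Y_R(p)=\sum_{0<|k|\le2R}1/e(p-k)$. By (1) and the count, $Y_R\prec R$ and $\sum_{p\in S}e(p)^{-2}Y_R(p)\prec R\min(R,\kappa)$. Therefore
$$\sum_{p\in S}e(p)^{-2}\big(R^{-3/2}Y_R(p)\big)^2\prec\min(1,\kappa/R).$$
Apply Minkowski's inequality over dyadic $R$. ∎

### 2.2 Particles and holes

**Lemma 2.** $0\le\xi(p)\le C$ *and* $|\xi(p)-\xi_F|\prec e(p)/\kappa$.

*Proof.* The first bound is clear, and so is the second for summable $v$. Otherwise write $v_k=\int 1_{|k|\le s}\,d\tau(s)$ with a positive measure satisfying $\tau([s,\infty))\le Cs^{-2}$.

The number of $q\in B$ with $0<|p-q|\le s$ equals the volume of the intersection of the two balls, up to $O(\min(s,\kappa)^2)$. That volume is a function of $|p|$ with Lipschitz constant $O(\min(s,\kappa)^2)$. Now use $\int\min(s,\kappa)^2d\tau\le C\log\kappa$ and $||p|-|p_0||\le Ce(p)/\kappa$. ∎

For $p\notin B$ set $c_p=a_p$ and $s_p=1$. For $p\in B$ set $c_p=a_p^*$ and $s_p=-1$. We say that $p,r$ are *opposite* if $s_p\ne s_r$. The Fermi sea $\Omega$ is the vacuum of the $c_p$, and colons denote normal ordering in the $c_p$. Define
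$$\omega(p)=e(p)-s_p(\xi(p)-\xi_F),\qquad K=\sum_p\omega(p)c_p^*c_p,\qquad\mathcal K=1+K/\kappa,\qquad\mathcal N=\sum_pc_p^*c_p .$$
By Lemma 2, $\omega=(1+o(1))e$ uniformly, and $|\omega-e|\le C$. With $\mu=\frac12(m_++m_-)-\xi_F$, Wick's theorem gives
$$\bigoplus_M(H_M-\mu M)=\text{const}+K+W,\qquad W=\frac12\sum_kg_k:\!\rho_k^*\rho_k\!:,\qquad\rho_k=\sum_qa_{q-k}^*a_q .$$
All inequalities below are on the sectors $M\le2N$. There we put
$$G=K+W-\inf\operatorname{spec}(K+W)\ge0 .$$
Testing with $\Omega$ shows that $G\ge K+W$. We do not yet know which sector contains the minimum.

For real $x\in\ell^2(L_k)$, let $b_k(x)=\sum_qx(q)c_{q-k}c_q$. Identify $L_{-k}$ with $L_k$ by $q\mapsto-q$. Let $u$ be the constant vector $1$, and let $h=\operatorname{diag}(\lambda_{k,q})$. Then
$$\rho_k=b_k(u)+b_{-k}^*(u)+D_k,$$
where $D_k$ is the second quantization, in the $c_p$, of a contraction. Hence $\|D_k\phi\|\le\|\mathcal N\phi\|$.

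We use two standard bounds. A normal-ordered quadratic operator with coefficients $x\in\ell^2$ maps $\phi$ to a vector of norm at most $C\|x\|_2\|(\mathcal N+1)^{1/2}\phi\|$. Also,
$$\Big\|\sum_rc_r^*\phi_r\Big\|^2\le\sum_r\|(\mathcal N+1)^{1/2}\phi_r\|^2 .\tag{5}$$

By Cauchy–Schwarz and (1),
$$\Big(\sum_{|p|\le2\kappa}\|c_p\phi\|\Big)^2\prec\kappa\langle\phi,K\phi\rangle,\qquad\mathcal N^2\prec\kappa K.\tag{6}$$
For the second bound, treat the modes $|p|\le2\kappa$ by Cauchy–Schwarz in the occupation basis. The number of particles with $|p|>2\kappa$ is at most both $2N$ and $CK/\kappa^2$. Since $[b_k(u),b_k^*(u)]\le|L_k|$, (6) implies
$$g_k\|\rho_k\phi\|\prec\alpha_k\|\phi\|+|k|^{-2}\kappa^{-1/2}\|K^{1/2}\phi\|\le2\alpha_k\|\mathcal K^{1/2}\phi\| .\tag{7}$$

### 2.3 Commutators

Given $p$ and $k$, write $r=p-s_pk$. Let $O_p$ be the set of $k$ for which $p,r$ are opposite. Then $[c_p,G]=\omega(p)c_p+J_p$, where $J_p=[c_p,W]=J_p^++J_p^-$ and
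$$J_p^+=s_p\sum_{k\in O_p}g_kc_r^*\rho_k,\qquad J_p^-=s_p\sum_{k\notin O_p}g_k\rho_kc_r .$$
For $c_{\mathbf p}=c_{p_1}\cdots c_{p_m}$, the Leibniz rule gives
$$[c_{\mathbf p},W]=\sum_{I\subset\{1,\dots,m\},\ 1\le|I|\le4}\pm W_{\mathbf p_I}\,c_{\mathbf p_{I^c}} .\tag{8}$$
Here $W_{p_1\dots p_j}$ is the iterated graded commutator of $c_{p_1},\dots,c_{p_j}$ with $W$. In particular $W_p=J_p$. The higher ones have the following form.

* $W_{pp'}=\{c_p,J_{p'}\}$ is the sum of a *direct term* and an operator $U_{pp'}$. The direct term is $\pm g_{p-p'}\rho_{\pm(p-p')}$ for opposite $p,p'$, and zero otherwise. For $(p,p')=(q-k,q)$ with $q\in L_k$, it is $g_k\rho_k$.
* $U_{pp'}$ comes from contracting $c_p$ with $\rho_k$. It is normal ordered and quadratic, with one coefficient $\pm g_k$ for each $k$. Hence $\|U_{pp'}\phi\|\le C\kappa^{-1}\|(\mathcal N+1)^{1/2}\phi\|$.
* For $j=3,4$ we have $\|W_{p_1\dots p_j}\|\le C\sum_{i<i'}g_{p_i-p_{i'}}$. For $j=4$ the operator vanishes unless $\sum_is_{p_i}p_i=0$.

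Every operator that we commute with $G$ is bounded on each sector, as is its commutator with $K$. It therefore preserves the domain. Identities for infinite sums follow by truncation.

## 3. A priori estimates

**Lemma 3.** *Fix $p$ and a sign, and write $x=(x_1,x_2,x_3)=(p\pm k,q-k,q)$. Let*
$$\Theta=\sum_{k,q}t(x):\!d^1_{x_1}d^2_{x_2}d^3_{x_3}\!:,\qquad t(x)\in\mathbb R,\quad |t(x)|\le\gamma_k,$$
*where each leg $d^i$ has a fixed type, $c$ or $c^*$. If $d^2,d^3$ have the same type, assume that $t(x)=0$ unless $q,q-k$ are opposite. Then*
$$\|\Theta\phi\|^2+\|\Theta^*\phi\|^2\prec\sum_k\gamma_k^2\min\Big\{|L_k|\,\|(\mathcal N+1)\phi\|^2,\ |L_k|\,\|\phi\|^2+\kappa\langle\phi,K\phi\rangle\Big\}.$$

*Proof.* Expand $\langle\phi,\{\Theta^*,\Theta\}\phi\rangle$ by Wick's theorem, with summation variables $x'$ and $x$. The uncontracted terms cancel because $\Theta$ is odd. A contraction joins two legs that have the same type in $\Theta$. In any one term, all contracted legs of $\Theta$ have the same type. Any two coordinates of $x$ determine $x$.

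*Three contractions* contribute at most $C\sum_k\gamma_k^2|L_k|\|\phi\|^2$.

*Two contractions* determine $x'$ from $x$ and conversely. They are therefore bounded by sums $\sum_xt(x)^2\|c_{x_j}\phi\|^2$, where $j$ is the free leg. If $j\ne1$, this is at most $\|\gamma\|_2^2\langle\phi,\mathcal N\phi\rangle$. If $j=1$, legs 2 and 3 have the same type, and it is at most $2\sum_k\gamma_k^2|L_k|\|\phi\|^2$.

*One contraction* imposes $x'_i=x_j$. Let $j_1,j_2$ and $i_1,i_2$ be the free legs. There are two cases.

Suppose that $j_1,j_2$ have the same type. The term is bounded by $\sum_z\|\Pi^i_z\phi\|\|\Pi_z^j\phi\|$, where
$$\Pi_z^j=\sum_{x:\,x_j=z}t(x)c_{x_{j_1}}c_{x_{j_2}} .$$
For $j\ne1$, Cauchy–Schwarz gives $\sum_z\|\Pi_z^j\phi\|^2\le\|\gamma\|_2^2\|\mathcal N\phi\|^2$. For $j=1$, the value $z$ fixes $k$, and each summand has a leg in $B$. Thus $\|\Pi^1_z\phi\|$ is bounded both by $C\gamma_k|L_k|^{1/2}\|(\mathcal N+1)^{1/2}\phi\|$ and by $2\gamma_k\sum_{q\in B}\|c_q\phi\|$.

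Suppose that $j_1,j_2$ have different types. The term is bounded by
$$\sum_{x'_i=x_j}|t(x)t(x')|\,\|c_{x_{j_1}}c_{x'_{i_1}}\phi\|\,\|c_{x_{j_2}}c_{x'_{i_2}}\phi\|,$$
where $j_1,i_1$ have different types in $\Theta$, and so do $j_2,i_2$. In particular $j_1\ne i_1$ and $j_2\ne i_2$. After exchanging the two factors if necessary, we have $j_1\ne1$ and $i_2\ne1$.

Apply Cauchy–Schwarz, pairing $t(x)$ with the first norm. The triple $(k,x_{j_1},x'_{i_1})$ determines $(x,x')$, and so does $(k',x'_{i_2},x_{j_2})$. The term is therefore at most $\|\gamma\|_2^2\|\mathcal N\phi\|^2$.

Combining these bounds with (6) proves the lemma. ∎

In particular, let $J$ be the part of $J_p$ with $k$ in a set $I$. Then
$$\|J\phi\|^2\prec\sum_{k\in I}\alpha_k^2\;\min\big\{\langle\phi,\mathcal K\phi\rangle,\ \|(\mathcal N+1)\phi\|^2\big\}.\tag{9}$$

**Lemma 4.** $\pm W\prec\kappa\mathcal K$, *and* $G\ge\frac12K-C_\varepsilon\kappa^{1+\varepsilon}$.

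*Proof.* Let $g'=g1_{|k|\ge R}$ with $R\geq1$, and let $W'$ be the corresponding interaction. Split $W'$ according to whether each leg lies in $B$, in $\{\kappa<|p|\le2\kappa\}$, or in $\{|p|>2\kappa\}$.

A piece with a leg in $\{|p|\le2\kappa\}$ has the form $\sum_{|p|\le2\kappa}c_p^*\Theta_p$ or its adjoint, with $\Theta_p$ as in Lemma 3. By that lemma and (6), the modulus of its expectation is
$$\prec\kappa^{1/2}\|\phi\|\|K^{1/2}\phi\|+\kappa\|g'\|_2\langle\phi,K\phi\rangle .$$

The remaining piece is the pair interaction $w'(x)=\sum_k g_k'e^{ik\cdot x}$ among the particles with $|p|>2\kappa$. Let $M'$ be their number. The Lieb–Thirring inequality on the torus states that, for fermions, $V\ge0$ and $\tau>0$,
$$\sum_jV(x_j)\le\tau\sum_j(1-\Delta_{x_j})+C\tau^{-3/2}\|V\|_{5/2}^{5/2}.$$
Apply it with $V=|w'(\cdot-x_i)|$ and $\tau=\kappa^{-2}\|w'\|_{5/2}$, and sum over $i$. Since $M'\le\min(2N,CK/\kappa^2)$, this piece is bounded by
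$$C\|w'\|_{5/2}M'(\kappa^{-2}K+\kappa^3)\le C\kappa\|g'\|_{5/3}K,$$
by Hausdorff–Young. Now $\kappa\|g'\|_2\le\kappa\|g'\|_{5/3}\le CR^{-1/5}$, so
$$|\langle\phi,W'\phi\rangle|\prec\kappa^{1/2}\|\phi\|\|K^{1/2}\phi\|+R^{-1/5}\langle\phi,K\phi\rangle .$$
Taking $R=1$ proves the first claim.

Wick's theorem gives $:\!\rho_k^*\rho_k\!:\ \ge\rho_k^*\rho_k-|L_k|-C\mathcal N$. Hence $W-W'\ge-C\kappa R^2-CR\mathcal N/\kappa$. Taking $R=\kappa^{\varepsilon/2}$ with $\varepsilon$ small proves the second claim. ∎

Since $|M-N|\le\mathcal N$, the spectral subspace $G\le\kappa$ lies in sectors with $|M-N|\prec\kappa$. All vectors used below therefore remain within $M\le2N$.

## 4. The number of excitations

Fix a small $\delta>0$ and put $\Lambda=\lceil\kappa^\delta\rceil$. Let $z(p)=1$ if $e(p)\le\Lambda$, and $z(p)=\Lambda$ otherwise. Then $z\le2e$. Set
$$Z=\Lambda^2+\sum_pz(p)c_p^*c_p .$$

**Lemma 5.** *For $\phi$ in the form domain of a sector $M<2N$,*
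$$\sum_{p\in S}z(p)\|(G+e(p))^{-1}J_p\phi\|^2\prec\Lambda^{-1}\langle\phi,Z\mathcal K\phi\rangle .$$

*Proof.* **The part $J_p^+$.** Let $P_E=1(G\le E)$ with $2E\le\min(\omega(r),\kappa)$. We have
$$(G+\omega(r))c_rP_E=c_rP_EG-J_rP_E .$$
By (9) and Lemma 4, $\|J_rP_E\|\prec1$. Since $G\ge0$, the identity gives $\|c_rP_E\|\le\frac12\|c_rP_E\|+\|J_rP_E\|/\omega(r)$. Hence
$$\|P_Ec_r^*\|=\|c_rP_E\|\prec1/e(r).\tag{10}$$

Split $J_p^+$ into $O(\log\kappa)$ parts $J_{p,E}$ according to $2E\le\min(\omega(r),\kappa)<4E$, with $E$ dyadic. By (9),
$$\|(G+e(p))^{-1}(1-P_E)J_{p,E}\phi\|^2\prec\sum_k\alpha_k^2\Big(\frac1{e(p)e(r)}+\frac1{\kappa^2}\Big)\langle\phi,\mathcal K\phi\rangle .$$
By (10) and (7),
$$\|(G+e(p))^{-1}P_EJ_{p,E}\phi\|\prec\frac1{e(p)}\sum_k\frac{\alpha_k}{e(r)}\,\|\mathcal K^{1/2}\phi\| .$$
Sum over $p\in S$ using (2) and (4). Including the weight $z\le\Lambda$, the contribution is $\prec\Lambda\langle\phi,\mathcal K\phi\rangle$. This suffices because $Z\ge\Lambda^2$.

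**The part of $J_p^-$ with $e(r)\le\Lambda$.** Use $z(p)/e(p)^2\le2/e(p)$, (9) and (2). The contribution is
$$\prec\sum_k\alpha_k^2\sum_{p\in S}\frac{\Lambda}{e(p)e(r)}\langle\phi,\mathcal K\phi\rangle\prec\Lambda\langle\phi,\mathcal K\phi\rangle .$$

**The part of $J_p^-$ with $e(r)>\Lambda$.** Put
$$\tau_r=\langle\phi,c_r^*c_r\mathcal K\phi\rangle=(1+\omega(r)/\kappa)\|c_r\phi\|^2+\kappa^{-1}\|K^{1/2}c_r\phi\|^2 .$$
On the range $R\le|k|<2R$, (1) gives $\sum\alpha_k^2(1+e(r)/\kappa)^{-1}\prec R^{-1}$, and also $\sum|k|^{-4}\le CR^{-1}$. The first bound in (7) and Cauchy–Schwarz yield
$$\Big(\sum_{\substack{R\le|k|<2R\\ e(r)>\Lambda}}g_k\|\rho_kc_r\phi\|\Big)^2\prec\frac1R\sum_{\substack{|r-p|<2R\\ e(r)>\Lambda}}\tau_r .$$
Multiply by $1/e(p)$ and sum over $p\in S$. By (1), the result is $\prec\min(1,\kappa/R)\sum_{e(r)>\Lambda}\tau_r$. The last sum is at most $\Lambda^{-1}\langle\phi,Z\mathcal K\phi\rangle$. Minkowski's inequality over dyadic $R$ completes the proof. ∎

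**Proposition 6.** *Let $G\Psi=\theta\Psi$, where $\theta\le3$ and $\Psi$ is normalized with definite particle number. Then $\langle\Psi,\mathcal N^m\Psi\rangle\prec1$ for every fixed $m$.*

*Proof.* Write $\langle\cdot\rangle$ for the expectation in $\Psi$.

**Step 1.** We claim that, for fixed $j\ge0$,
$$\langle Z^j\mathcal K\rangle\prec\langle Z^j\rangle.\tag{11}$$
Let $f=f(Z)=Z^{j/2}$. The eigenvalue equation gives
$$\langle f(G-\theta)f\rangle=-\tfrac12\langle[f,[f,W]]\rangle .$$
Write $W=\sum_sW^{(s)}$, where $W^{(s)}$ shifts $Z$ by $s$. At most 81 values of $s$ occur, and $|s|\le4\Lambda$. Each $W^{(s)}$ is a Fourier coefficient of $e^{itZ}We^{-itZ}$, so Lemma 4 gives $\|\mathcal K^{-1/2}W^{(s)}\mathcal K^{-1/2}\|\prec\kappa$. Moreover,
$$[f,[f,W^{(s)}]]=fW^{(s)}\frac{(f(Z+s)-f(Z))^2}{f(Z+s)f(Z)}f .$$
The fraction is $O(\Lambda^{-2})$ because $Z\ge\Lambda^2$. The lower bound in Lemma 4 now gives $\langle Z^j\mathcal K\rangle\prec\langle Z^j\rangle+\Lambda^{-2}\langle Z^j\mathcal K\rangle$, which proves (11).

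**Step 2.** Let $m\ge20$, so that $\sum_i\omega(p_i)-\theta\ge c\sum_ie(p_i)$. By (8),
$$\Big(G-\theta+\sum_{i=1}^m\omega(p_i)\Big)c_{\mathbf p}\Psi=\sum_{1\le|I|\le4}\pm W_{\mathbf p_I}c_{\mathbf p_{I^c}}\Psi .$$
Invert the operator on the left, take squared norms, and sum over distinct $p_i\in S$ with weight $z(\mathbf p)=\prod_iz(p_i)$.

For $|I|=1$ we apply Lemma 5. For $|I|=j\ge2$, Section 2.3, (1) and (2) give
$$\sum_{\mathbf p\in S^j}\frac{\|W_{\mathbf p}\phi\|^2}{(\sum_ie(p_i))^2}\prec\langle\phi,(\mathcal K+\mathcal N)\phi\rangle .$$
Indeed, the direct terms give the factor $\sum_k\alpha_k^2\sum_{p\in S}(e(p)e(p-k))^{-1}\prec1$. The terms $U_{pp'}$ give $\kappa^{-2}(\sum_{p\in S}1/e(p))^2\prec1$. The terms with $j=3,4$ give $|S|\sum_kg_k^2\sum_{p\in S}(e(p)e(p-k))^{-1}\prec1$.

To sum over the other indices, we use $\sum_pz(p)c_p^*Fc_p\le ZF$. This holds for every nonnegative nondecreasing function $F$ of the occupation numbers. With (11), we obtain
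$$\sum_{\mathbf p\in S^m}z(\mathbf p)\|c_{\mathbf p}\Psi\|^2\prec\Lambda^{-1}\langle Z^m\rangle+\Lambda^4\langle Z^{m-1}\rangle .$$

**Step 3.** Let $Z_S=\sum_{p\in S}z(p)c_p^*c_p$, and work in the occupation basis. If $Z_S\ge Z/2$, then
$$\sum_{\mathbf p\in S^m}z(\mathbf p)c_{\mathbf p}^*c_{\mathbf p}\ge(Z_S-m\Lambda)^m\ge(Z/4)^m .$$
Otherwise $Z\le2(Z-Z_S)\le C\Lambda^2\mathcal K$. Using (11) once more,
$$\langle Z^m\rangle\prec\Lambda^{-1}\langle Z^m\rangle+\Lambda^4\langle Z^{m-1}\rangle .$$
Absorb the first term and apply Hölder's inequality. This gives $\langle\mathcal N^m\rangle\le\langle Z^m\rangle\prec\Lambda^{4m}$. Since $\delta$ is arbitrary, the result follows. ∎

## 5. Operators that almost annihilate the ground state

### 5.1 The pair amplitude

We suppress the index $k$ when it is fixed.

**Lemma 7.** *There is $c>0$ such that, for each $k$, some $y\in[c,1]^{L_k}$ and the matrix*
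$$T(q,q')=\frac{g\,y(q)y(q')}{\lambda_q+\lambda_{q'}}$$
*satisfy*
$$Tu=u-y,\qquad hT+Th=g\,yy^{\mathsf T}.\tag{12}$$
*The norm of $T$ on $\ell^1$, $\ell^2$ and $\ell^\infty$ is at most $1-c$. Moreover, $\|T\|_{\rm HS}\le Cv_k$ and*
$$\nu_{k,q}=\big(T^2(1-T^2)^{-1}\big)(q,q).$$

*Proof.* Brouwer's theorem on $[0,1]^{L_k}$ gives a solution of
$$y(q)=\Big(1+g\sum_{q'}\frac{y(q')}{\lambda_q+\lambda_{q'}}\Big)^{-1},$$
and (C) gives $y\ge c$. This proves (12). The matrix $T$ is symmetric with nonnegative entries and row sums $1-y(q)$, which gives the three norm bounds. Also $\|T\|_{\rm HS}\le g\sum_q\lambda_q^{-1}\le Cv_k$.

Put $\Xi=(1-T)(1+T)^{-1}>0$. By (12), $h=\Xi(h+2g\,uu^{\mathsf T})\Xi$. Hence $\mathsf E=h^{1/2}\Xi^{-1}h^{1/2}>0$ satisfies $\mathsf E^2=h^2+2g\,h^{1/2}uu^{\mathsf T}h^{1/2}$. The rank-one resolvent formula gives
$$(\mathsf E^2+t^2)^{-1}(q,q)=\frac1{\lambda_q^2+t^2}-\frac{2g\lambda_q(\lambda_q^2+t^2)^{-2}}{1+2g\sum_{q'}\lambda_{q'}(\lambda_{q'}^2+t^2)^{-1}} .$$
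Insert this into
$$\mathsf E^{-1}=\frac2\pi\int_0^\infty\frac{dt}{\mathsf E^2+t^2},\qquad\mathsf E=\frac2\pi\int_0^\infty\Big(1-\frac{t^2}{\mathsf E^2+t^2}\Big)dt .$$
The diagonal entry of $T^2(1-T^2)^{-1}=\frac14(\Xi+\Xi^{-1}-2)$ is then
$$\tfrac14\big(\lambda_q\mathsf E^{-1}(q,q)+\lambda_q^{-1}\mathsf E(q,q)-2\big)=\nu_{k,q}.\qquad∎$$

Choose $T_{-k}=T_k$. For $k\in O_p$, let $q=q(p,k)\in L_k$ be the one of $p,r$ that lies outside $B$. Then $\lambda_{k,q}=e(p)+e(r)$. Let $x_{p,k}=T_k(\cdot,q)$, and define
$$\beta_k(x)=b_k(x)+b_{-k}^*(T_kx),\qquad Q_p=s_p\sum_{k\in O_p}c_r^*b_{-k}^*(x_{p,k}),\qquad A_p=c_p+Q_p .$$

### 5.2 Equations of motion

Write $X=\mathcal O(a)$ if $X$ changes $\mathcal N$ by a bounded amount and $\|X\phi\|\prec a\|(\mathcal N+1)^C\phi\|$ for a fixed $C$. This notation is compatible with products and adjoints. We have
$$J_p=\mathcal O(1),\quad D_k=\mathcal O(1),\quad g_k\rho_k=\mathcal O(\alpha_k),\quad U_{pp'}=\mathcal O(\kappa^{-1}),\quad b_k(x)=\mathcal O(\|x\|_2).$$
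By (5), if $X_r=\mathcal O(t_r)$ and $X_{rr'}=\mathcal O(t_{rr'})$ uniformly, then
$$\sum_rc_r^*X_r=\mathcal O(\|t\|_2),\qquad\sum_{r,r'}c_r^*c_{r'}^*X_{rr'}=\mathcal O(\|t\|_2).\tag{13}$$
Put $\|x\|_*=\|x\|_2+\kappa^{-1}\|x\|_1$. By (2) and (C), $\|h^{-1}u\|_*\prec1$.

**Lemma 8.** (a) $[b_k(x),G]=b_k(hx)+g_k\langle u,x\rangle\rho_k+\mathcal O(\|x\|_*)$.

(b) *Fix $\ell\in\mathbb Z^3$ and a sign $s$. Let $Q=\sum_{k\in I}c_{r_k}^*b_k^*(x_k)$, where $r_k=s(\ell-k)$ and $s_{r_k}=s$ for $k\in I$. Suppose that $|x_k(q)|\le g_k/(e(r_k)+\lambda_{k,q})$. Then $Q=\mathcal O(\kappa^{-1})$ and*
$$[W,Q]=\sum_{k\in I}g_k\langle u,x_k\rangle c_{r_k}^*\rho_k^*+\mathcal O(\kappa^{-1}).$$

*Proof.* (a) Use (8). The terms with one contraction are $\mathcal O(\|x\|_2)$ by the adjoint of (13). The terms $U$ are $\mathcal O(\kappa^{-1}\|x\|_1)$. Replacing $\omega$ by $e$ in the commutator with $K$ costs $\mathcal O(\|x\|_2)$.

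(b) By (2), $\sum_k\|x_k\|_2^2\prec\kappa^{-2}$ and $\sum_k\|x_k\|_2\prec1$. By (C), $\|x_k\|_1\le Cv_k$. Any two of the legs $r_k,q,q-k$ determine $(k,q)$. Thus (13) bounds $Q$, and also the terms with one contraction in the adjoint of (8), by $\mathcal O(\kappa^{-1})$.

Next consider two contractions. If the free leg is $r_k$, the direct terms give the stated main term. By (13), the terms $U$ are $\mathcal O(\kappa^{-1}\|v\|_2)$.

If the free leg is $w\in\{q,q-k\}$, the terms $U$ are $\mathcal O(\kappa^{-1}\sum_k\|x_k\|_2)$. By momentum conservation, a direct term is then $\mathcal O(\alpha_{\ell-s_ww})$. For fixed $w$, the absolute values of its coefficients sum to at most $\sum_kg_k/e(r_k)\prec\kappa^{-1}$, by (3). Applying (13) in $w$ gives $\mathcal O(\kappa^{-1})$.

Finally, three contractions contribute at most $C\sum_k(g_k\|x_k\|_1+\|g\|_2\|x_k\|_2)\prec\kappa^{-1}$. ∎

### 5.3 Estimates on low eigenvectors

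Fix $\eta\in(0,\frac14)$. Let $\Psi$ be a normalized eigenvector of $G$ with eigenvalue $\theta$ and particle number $M$. Call $\Psi$ *admissible* if
$$\theta\le\Delta-\eta,\qquad\text{and}\qquad G\ge\theta-\Delta/2+\eta\ \text{ on the sectors }M\pm1 .$$
This is automatic when $\theta\le\Delta/2-\eta$.

Until the end of Section 6, $\Psi$ is admissible and $G'=G-\theta$. Then $G'+\lambda_{k,q}\ge c\lambda_{k,q}$, and $G'+\omega(p)\ge ce(p)$ on the sectors $M\pm1$.

Put $\sigma(p)=\|c_p\Psi\|=n(p)^{1/2}$. By Proposition 6, $X=\mathcal O(a)$ implies $\|X\Psi\|\prec a$. That proposition also shows that the part of $\Psi$ with $\mathcal N>\kappa^\varepsilon$ is smaller than every power of $\kappa$. Splitting at this value gives, for fixed $j$, $X=\mathcal O(\kappa^C)$ and $t_r\ge0$,
$$\begin{aligned}\|(\mathcal N+1)^jX\Psi\|&\prec\|X\Psi\|+\kappa^{-10},\\ \sum_rt_r\|(\mathcal N+1)^jc_r\Psi\|&\prec\sum_rt_r\sigma(r)+\kappa^{-10}\|t\|_2 .\end{aligned}\tag{14}$$

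**Lemma 9.** $\|\beta_k(x)\Psi\|\prec\|x\|_\infty$.

*Proof.* By (12), $\rho_k-b_{-k}^*(y)=\beta_k(u)+D_k$. Lemma 8(a), its adjoint and (12) therefore give
$$[\beta_k(x),G]=\beta_k(hx)+g\langle y,x\rangle\beta_k(u)+\mathcal R(x),$$
where $\mathcal R(x)=\mathcal O(\|x\|_*)$ is linear in $x$. Apply this to $\Psi$ for each coordinate vector, invert $G'+\lambda_q$, and sum. We get
$$\beta_k(x)\Psi=-g\sum_q\frac{x(q)y(q)}{G'+\lambda_q}\,\beta_k(u)\Psi-\int_0^\infty e^{-tG'}\mathcal R(e^{-th}x)\Psi\,dt .$$
The norm of the integral is $\prec\|x\|_\infty\int_0^\infty\|e^{-cth}u\|_*\,dt$. The $\lambda_q$ fall into $O(\log\kappa)$ dyadic ranges, and each range contributes at most $C\|h^{-1}u\|_*\prec1$ to the last integral.

For $x=u$, the operator $g\sum_qy(q)(G'+\lambda_q)^{-1}$ is nonnegative. Moving it to the left gives $\|\beta_k(u)\Psi\|\prec1$. The general case follows from the same identity and (C). ∎

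**Lemma 10.** *For $|p|\le2\kappa$ and any set $I$ disjoint from $O_p$,*
$$\Big\|\sum_{k\in I}g_k\rho_kc_r\Psi\Big\|\prec\kappa^{-1}+\sup_{k\in I}\sigma(r).$$

*Proof.* The part with $D_k$ is at most $\|g\|_2\|\mathcal N^{3/2}\Psi\|\prec\kappa^{-1}$. By (5), the squared norm of the part with $b_{-k}^*(u)$ is at most $C\sum_{k\in I}\alpha_k^2\|(\mathcal N+1)c_r\Psi\|^2$, and (14) applies.

It remains to bound $\sum_{k\in I}g_kb_k(u)c_r\Psi$. By Lemma 3, the terms with $|k|>\kappa^3$ contribute $O_\prec(\kappa^{-1})$. Split the other terms into $O(\log\kappa)$ classes according to
$$E\le E_{k,q}:=\omega(r)+\omega(q)+\omega(q-k)<2E .$$
For one class, put $F(t)=\sum g_ke^{-tE_{k,q}}c_{q-k}c_qc_r$. Differentiating $e^{-tG'}F(t)\Psi$ gives
$$F(0)\Psi=-\int_0^\infty e^{-tG'}[F(t),W]\Psi\,dt .$$
Here $\theta\le\frac34E_{k,q}$, so
$$e^{t\theta}e^{-tE_{k,q}}\le\frac{CEe^{-tE/4}}{e(r)+\lambda_{k,q}} .$$
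Apply the adjoint of Lemma 8(b) and integrate in $t$. This gives
$$\|F(0)\Psi\|\prec\kappa^{-1}+\sum_{k\in I}v_k\alpha_k\|(\mathcal N+1)^Cc_r\Psi\| .$$
Conclude with $\sum_kv_k\alpha_k\le C$ and (14). ∎

**Proposition 11.** *For all $p$, we have $\sigma(p)\prec(\kappa+e(p))^{-1}$ and $\|A_p\Psi\|\prec1/e(p)$. For $|p|\le2\kappa$,*
$$\|A_p\Psi\|\prec\frac1{\kappa\,e(p)} .$$

*Proof.* The identity $(G'+\omega(p))c_p\Psi=-J_p\Psi$ gives $\sigma(p)\prec1/e(p)$. Since $\|x_{p,k}\|_\infty\le g_k/e(p)$, we have $Q_p=\mathcal O(1/e(p))$. Thus $\|A_p\Psi\|\prec1/e(p)$, and all claims for $|p|>2\kappa$ follow.

Let $|p|\le2\kappa$. By (12),
$$\langle u,x_{p,k}\rangle=1-y_k(q),\qquad(e(r)+h)x_{p,k}=g_ky_k(q)y_k-e(p)x_{p,k}.$$
Lemma 8(b) and $|\omega-e|\le C$ give $Q_p=\mathcal O(\kappa^{-1})$ and
$$[Q_p,G]=\omega(p)Q_p-s_p\sum_{k\in O_p}g_kc_r^*\Big(y_k(q)b_{-k}^*(y_k)+(1-y_k(q))\rho_k\Big)+\mathcal O(\kappa^{-1}).$$
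Adding $[c_p,G]$, we find
$$[A_p,G]=\omega(p)A_p+J_p^-+s_p\sum_{k\in O_p}g_ky_k(q)c_r^*\big(\beta_k(u)+D_k\big)+\mathcal O(\kappa^{-1}).$$
On $\Psi$, the last sum has norm $\prec\|g\|_2$, by (5), Lemma 9 and (14). Hence
$$(G'+\omega(p))A_p\Psi=-J_p^-\Psi+O_\prec(\kappa^{-1}).\tag{15}$$

Let $\Lambda=\kappa^\delta$, $\sigma_*=\sup_p\sigma(p)$ and $\sigma_>=\sup_{e(p)>\Lambda}\sigma(p)$. Since $\sigma(p)\le\|A_p\Psi\|+\|Q_p\Psi\|$, (15) and Lemma 10 give
$$\sigma_>\prec\kappa^{-1}+\sigma_*/\Lambda.\tag{16}$$

To bound $\sigma_*$, we treat the terms of $J_p^-$ with $e(r)\le\Lambda$ separately. Put
$$X_k=\frac{b_{-k}^*(h^{-1}u)-b_k(h^{-1}u)}{1+2g_k\langle u,h^{-1}u\rangle}=\mathcal O(1).$$
Lemma 8(a) gives $[G,X_k]=\rho_k+\mathcal O(1)$. For $e(r)\le\Lambda$ we have $[G,c_r]=\mathcal O(\Lambda)$, and therefore
$$\rho_kc_r\Psi=G'X_kc_r\Psi+O_\prec(\Lambda).$$
The operator $G'(G'+\omega(p))^{-1}$ is uniformly bounded on the sectors $M\pm1$. By (3), $\sum_{k:\,e(r)\le\Lambda}g_k\prec\Lambda/\kappa$. These terms therefore contribute $\prec\Lambda^2/\kappa$ to $\|A_p\Psi\|$.

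Lemma 10 bounds the other terms by $\kappa^{-1}+\sigma_>$. With (16), we obtain $\sigma_*\prec\Lambda^2/\kappa+\sigma_*/\Lambda$. Since $\delta$ is arbitrary, $\sigma_*\prec\kappa^{-1}$. Inserting this into Lemma 10 and (15) proves the last claim. ∎

## 6. The momentum distribution

Let $|p|\le2\kappa$. By Proposition 11 and $\|Q_p\Psi\|\prec\kappa^{-1}$,
$$n(p)=\|Q_p\Psi\|^2+O_\prec\big(\kappa^{-2}/e(p)\big).$$
For $k\in O_p$, write $r_k=p-s_pk$ and $\phi_k=b_{-k}^*(x_{p,k})\Psi$. The anticommutation relations give
$$\|Q_p\Psi\|^2=\sum_k\|\phi_k\|^2-\sum_{k,l}\langle c_{r_l}\phi_k,c_{r_k}\phi_l\rangle .\tag{17}$$

**The second sum.** At most one pair in $b_{-k}^*(x_{p,k})$ contains the mode $r_l$, and its coefficient is at most $g_k/(e(p)+e(r_l))$. Also $\|x_{p,k}\|_2\prec g_k$ by (2). Thus
$$\|c_{r_l}\phi_k\|\prec g_kt_l,\qquad t_l=\frac1{e(p)+e(r_l)}+\|(\mathcal N+1)c_{r_l}\Psi\| .$$
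By (3), (14) and Proposition 11, the modulus of the second sum is
$$\prec\Big(\sum_kg_kt_k\Big)^2\prec\big(\kappa^{-1}e(p)^{-1/2}+\kappa^{-2}\big)^2\prec\kappa^{-2}/e(p).$$

**The first sum.** Let $\Gamma_k(x)=\|b_k^*(x)\Psi\|^2$. We have
$$[b_k(x),b_k^*(x)]=\sum_qx(q)^2(1-c_q^*c_q-c_{q-k}^*c_{q-k}).$$
By Lemma 9, $b_k(x)\Psi=-b_{-k}^*(T_kx)\Psi+O_\prec(\|x\|_\infty)$. Since $n(q)\prec\kappa^{-2}$ for all $q$, it follows that
$$\Gamma_k(x)=\|x\|_2^2+\Gamma_{-k}(T_kx)+O_\prec\big(\|x\|_2\|x\|_\infty+\kappa^{-2}\|x\|_2^2\big).$$
The matrix $T_k$ contracts both norms by the factor $1-c$. Iteration therefore gives $\Gamma_k(x)=\langle x,(1-T_k^2)^{-1}x\rangle$, with an error of the same form.

For $x=x_{p,k}$, the main term is $\nu_{k,q}$ by Lemma 7. The error is $\prec g_k^2(1/e(p)+\kappa^{-2})$. Summing over $k$ yields
$$|n(p)-n^{\rm RPA}(p)|\prec\kappa^{-2}/e(p).\tag{18}$$

For $|p|>2\kappa$, both $n(p)$ and $n^{\rm RPA}(p)\le C\sum_k\|x_{p,k}\|_2^2$ are $\prec e(p)^{-2}$. So (18) holds for all $p$.

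Now use (1) for $|p|\le2\kappa$, and $\sum_{|p|>2\kappa}e(p)^{-2}\le C/\kappa$ for the other modes. This gives
$$\sum_p|n(p)-n^{\rm RPA}(p)|\prec\kappa^{-1},\qquad\sum_p\|A_p\Psi\|^2\prec\kappa^{-1},\qquad\langle\Psi,\mathcal N\Psi\rangle\le C.\tag{19}$$
The last bound uses $\sum_pn^{\rm RPA}(p)\le C\sum_k\|T_k\|_{\rm HS}^2\le C$.

**Sharpness.** Fix $k$ with $v_k>0$. Each lattice line parallel to $k$ that meets $B$ contains a point of $L_k$, so $|L_k|\ge c\kappa^2$. For $p\in L_k$, Lemma 7 gives $n^{\rm RPA}(p)\ge T_k^2(p,p)\ge c_k\kappa^{-2}$. By (18), $n(p)/n^{\rm RPA}(p)\to1$ uniformly for $p\in L_k$ with $e(p)\ge\kappa^\delta$, for any fixed $\delta\in(0,1)$. By (1), this covers all but $o(\kappa^2)$ points of $L_k$. Thus the exponent $2$ is optimal. For $e(p)=O(1)$, we claim only the upper bound $n(p)\prec\kappa^{-2}$.

## 7. Uniqueness, gap and binding energies

**Lemma 12.** *For large $\kappa$, no unit vector $\Phi\perp\Omega$ is a linear combination of at most two orthonormal admissible vectors.*

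*Proof.* Suppose that such $\Phi$ exist along a sequence $\kappa\to\infty$. By (19), $\langle\Phi,\mathcal N\Phi\rangle\le C$ and $\sum_p\|A_p\Phi\|^2\to0$.

Let $\Phi_j$ be the component with $\mathcal N=j$, and set $\Phi_j=0$ for $j<0$. Since $Q_p$ creates three excitations,
$$c_p\Phi_j=(A_p\Phi)_{j-1}-Q_p\Phi_{j-4}.$$
We have $\sum_{p,k}\|x_{p,k}\|_2^2=2\sum_k\|T_k\|_{\rm HS}^2\le C$. Taking the $\ell^2$ norm in $p$ and using (5) gives
$$\sqrt j\,\|\Phi_j\|\le o(1)+C_j\|\Phi_{j-4}\| .$$
Since $\Phi_0=0$, induction gives $\Phi_j\to0$ for every fixed $j$. This contradicts $\|\Phi\|=1$ and $\langle\Phi,\mathcal N\Phi\rangle\le C$. ∎

**Proof of Theorem 1.** All eigenvectors of $G$ with definite particle number and $\theta\le\Delta/2-\eta$ are admissible. By Lemma 12, they span a one-dimensional space that is not orthogonal to $\Omega$. Hence $G$ has a unique ground state $\Psi$, and $\Psi$ has $N$ particles. It is therefore the unique ground state of $H_N$. The estimates are Proposition 11, (18) and (19). ∎

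**Proof of Theorem 2.** *Lower bounds.* The preceding argument gives $G\ge\Delta/2-\eta$ on the sectors $N\pm1$. Consequently, every $N$-particle eigenvector with $\theta\le\Delta-2\eta$ is admissible. By Lemma 12, the gap of $H_N$ is at least $\Delta-2\eta$. Here $\eta>0$ is arbitrarily small.

*Upper bounds.* Following [N], we use $c_p^*\Psi$ as a trial state, with $e(p)=\Delta/2$. Its squared norm is $1-n(p)\to1$, and
$$\langle c_p^*\Psi,Gc_p^*\Psi\rangle=\omega(p)\|c_p^*\Psi\|^2+\langle c_p^*\Psi,J_p^*\Psi\rangle .$$
Since $\{c_p,J_p^*\}=\sum_k\pm g_kc_r^*c_r$,
$$|\langle c_p^*\Psi,J_p^*\Psi\rangle|\le C\kappa^{-1}\langle\Psi,\mathcal N\Psi\rangle+\sigma(p)\|J_p\Psi\|\prec\kappa^{-1}.\tag{20}$$
Choose $p$ outside $B$ and then inside $B$. Together with the lower bound, this shows that the minimum of $G$ on each of the sectors $N\pm1$ is $\Delta/2+o(1)$. These minima equal $E_{N\pm1}-E_N\mp\mu$, which proves the two binding energy formulas.

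Finally, choose $p,p'$ with $|p|^2=m_+$, $|p'|^2=m_-$ and $p\cdot p'\le0$. The vector $\phi=c_p^*c_{p'}^*\Psi$ has $N$ particles and norm $1-o(1)$. By uniqueness, $\Psi$ has definite total momentum, so $\phi\perp\Psi$. By (8),
$$G\phi=(\omega(p)+\omega(p'))\phi\pm c_{p'}^*J_p^*\Psi\pm c_p^*J_{p'}^*\Psi\pm W_{pp'}^*\Psi .$$
We have $c_{p'}\phi=-c_p^*\Psi+O_\prec(\kappa^{-1})$ and $c_p\phi=c_{p'}^*\Psi+O_\prec(\kappa^{-1})$. By (20), the inner products of $\phi$ with the two middle terms are $O_\prec(\kappa^{-1})$. Since $|p-p'|\ge\kappa$, we also have $W_{pp'}=\mathcal O(\kappa^{-1})$. Hence $\langle\phi,G\phi\rangle=\Delta+o(1)$, which is the matching upper bound on the gap. ∎
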